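\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,geometry,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\PR}{\mathbb P}
\newcommand{\EX}{\mathbb E}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sL}{\mathcal L}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\sW}{\mathcal W}
\newcommand{\ii}{\mathfrak i}
\newcommand{\ud}{\mathrm d}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Removability of Loewner traces driven by L\'evy processes}
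\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the boundary of the Loewner hull driven by an arbitrary L\'evy process is a.s.\ conformally removable. This answers a question of Peltola and Schreuder about the critical diffusivity $\kappa=4$, where neither H\"older regularity nor a coupling with the Gaussian free field is available. In fact, there is $\kappa_0>4$ such that, for every $\kappa\in(0,\kappa_0)$ and every L\'evy measure, the whole range of the evolution, including the boundaries of swallowed regions, is a.s.\ removable for continuous $W^{1,2}$ functions.

In the absence of jumps, this gives a short new proof, from the Loewner equation alone, of the theorems of Kavvadias, Miller, and Schoug for $\SLE_4$ and for $\SLE_\kappa$ with $\kappa$ slightly above $4$. The argument is a renormalization of an annulus resistance. The necessary decoupling comes from the fact that the future of the trace revisits very few of the small balls already reached by its past.
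\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article concerns the conformal rigidity of random Loewner hulls. A closed planar set is \emph{conformally removable} if every homeomorphism that is conformal off the set is conformal everywhere. Such a set is determined by its conformal welding, which is why the property matters for the Schramm--Loewner evolution $\SLE_\kappa$ and for Liouville quantum gravity~\cite{She}.

The standard test is that of Jones and Smirnov~\cite{JS}: boundaries of H\"older domains are removable. By~\cite{RS}, it applies to the boundaries of $\SLE_\kappa$ hulls when $\kappa\neq4$. For $\SLE_4$, the Jones--Smirnov condition fails~\cite{KMS1}, and removability was an open problem of Sheffield until its solution by Kavvadias, Miller, and Schoug~\cite{KMS2}. The same authors~\cite{KMS3} proved removability of the range of a non-simple $\SLE_\kappa$ whenever its graph of bubbles is connected, which holds for $\kappa$ up to about $5.62$~\cite{GP}. Both proofs rely on couplings with the Gaussian free field. Some special structure is certainly needed: the Sierpi\'nski gasket~\cite{Nta1} and the graph of Brownian motion~\cite{Liu} are not removable.

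Replacing the Brownian driver by a L\'evy process keeps the domain Markov property but produces branching hulls~\cite{ROKG,GW,CR}. Peltola and Schreuder~\cite{PS} showed that these hulls bound H\"older domains, and so have removable boundaries, whenever the diffusivity satisfies $\kappa\ne4$. (See also~\cite{PS2} for the deterministic theory.) They raised the question of removability at $\kappa=4$, noting that no free field coupling is available and that the jumps might destroy the property. We answer this question affirmatively for every L\'evy measure.

\medskip
{\bf Statements of main results.}
Consider a L\'evy process
\begin{align}\label{eq:driver}
W(t)=at+\sqrt\kappa B(t)+\int_{|v|\le1}v\,\widetilde N(t,\ud v)+\int_{|v|>1}v\,N(t,\ud v),\qquad a\in\bR,\ \kappa\ge0.
\end{align}
Here $B$ is a standard Brownian motion, $N$ is an independent Poisson point process with L\'evy measure $\nu$, and $\widetilde N$ is its compensated version. The Loewner equation
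\[
\partial_t^+g_t(z)=\frac{2}{g_t(z)-W(t)},\qquad g_0(z)=z,
\]
defines hulls $K_t$ and conformal maps $g_t$ from $H_t:=\bH\setminus K_t$ onto the upper half-plane $\bH$. We write $f_t:=g_t^{-1}$ and define the \emph{range} of the evolution as
\[
\Sigma_t:=\overline{\textstyle\bigcup_{s\le t}\partial H_s}.
\]
This is a connected set containing $\bR$ and all $\partial K_s$ with $s\le t$. If the chain is generated by a c\`adl\`ag trace $\gamma$, then $\Sigma_t=\bR\cup\overline{\gamma[0,t]}$.

\begin{defn}
A relatively closed subset $A$ of an open set $U\subset\bC$ is \emph{removable in $U$} if it has zero area and, for each open $U'\subset U$, every continuous $u\colon U'\to\bR$ in $W^{1,2}(U'\setminus A)$ belongs to $W^{1,2}(U')$. When $U=\bC$, we simply call $A$ \emph{removable}.
\end{defn}

Removable sets are conformally and quasiconformally removable (Section~\ref{subsec:rem}). See~\cite{Nta2} for recent work on these notions.

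\begin{thm}\label{thm:range}
There exists $\kappa_0>4$ with the following property. Fix $\kappa\in(0,\kappa_0)$, $a\in\bR$, and a L\'evy measure $\nu$. Then almost surely, for all $t\ge0$, the range $\Sigma_t$ is removable and has Hausdorff dimension less than two.
\end{thm}

\begin{thm}\label{thm:boundary}
Fix $t\ge0$ and an arbitrary L\'evy process $W$. Then $\partial K_t$ is almost surely removable.
\end{thm}

\begin{cor}\label{cor:weld}
In the setting of Theorem~\ref{thm:boundary}, the map $f_t$ a.s.\ extends continuously to $\overline\bH$, and the following holds a.s.\ on the event that $K_t$ has empty interior. Let $K$ be any hull with empty interior whose normalized map $f\colon\bH\to\bH\setminus K$ extends continuously to $\overline\bH$. If $f$ and $f_t$ identify the same pairs of real points, then $f=f_t$.
\end{cor}

Theorem~\ref{thm:boundary} is new at $\kappa=4$ for $\nu\ne0$. The dimension bound at $\kappa=4$ was also predicted in~\cite{PS}. Our $\kappa_0$ is not explicit, so for $\nu=0$ we recover~\cite{KMS2}, but only part of the parameter range of~\cite{KMS3}.

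As in~\cite{KMS2}, we verify absolute continuity on lines by controlling functions in small annuli that meet the set. The control is obtained differently. We say that an annulus has large \emph{resistance} if some function with little energy off $\Sigma_t$ has many level lines crossing it. A large resistance forces one level line to pass through at least $\rho^{-1}$ annuli of relative size $\rho$, all of large resistance. On the other hand, after any stopping time, the trace revisits at most $\rho^{-3/4}$ of the $\rho$-balls it has already reached (Proposition~\ref{prop:revisit}). So many of the small annuli are completed in disjoint time intervals, and the Markov property multiplies their probabilities. This gives a recursion of a kind familiar in percolation theory, e.g.~\cite{Gou}. To start it, we compare with a simple $\SLE$ at a single scale, and cross strands of the trace along a tree of good time intervals, in the spirit of~\cite{CCD}. The only facts about $\SLE_\kappa$, $\kappa\le4$, that we import are simplicity and transience.

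\section{Removable sets and Loewner chains: basic properties}

This section is deterministic. Section~\ref{subsec:rem} gives a criterion for removability, and Section~\ref{subsec:LC} collects the facts about Loewner chains that we need.

\subsection{A sufficient condition for removability}\label{subsec:rem}

We use three elementary facts.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Lines are removable, and so are closed subsets of removable sets. Removability is a local property (multiply by cutoff functions), and it is preserved by conformal maps of the ambient open set.
\item\label{R2} If $A\subset A'$ are closed, $A$ is removable, and $A'\setminus A$ is removable in $\bC\setminus A$, then $A'$ is removable.
\item\label{R3} A homeomorphism $\Phi$ that is (quasi)conformal off a removable set is (quasi)conformal. Indeed, $|D\Phi|^2$ is bounded by a multiple of the Jacobian, which is locally integrable, so $\Phi\in W^{1,2}_{\rm loc}$.
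\end{enumerate}

Let $\Sigma$ be closed and $U$ open. A function $u\colon U\to\bR$ is \emph{$\Sigma$-admissible} if it is continuous on $U$, harmonic on $U\setminus\Sigma$, and has finite energy
\[
\sE(u,U):=\int_{U\setminus\Sigma}|\nabla u|^2.
\]
Let $\ell(u;z,r,R)$ be the Lebesgue measure of the compact set of levels $c$ for which $\{u=c\}\cap\overline{B(z,R)}$ contains a continuum meeting both $\overline{B(z,r)}$ and $\partial B(z,R)$. Any continuum in $\{u=c\}$ that meets $\overline{B(z,r)}$ and leaves $B(z,R)$ has such a subcontinuum. Put
\[
\sG_\rho:=\tfrac{\rho}{100}(\bZ+\ii\bZ)\cap\bH,\qquad \ell_\rho(u,z):=\ell\big(u;z,\tfrac{\rho}{100},\tfrac\rho2\big).
\]

\begin{lem}\label{lem:criterion}
Let $\Sigma$ be closed and connected, with $\bR\subset\Sigma\subset\overline\bH$ and $\Sigma\setminus\bR$ bounded. Fix $\theta\in(0,1/2)$. Suppose that for each closed rectangle $Q\subset\bH$ and all sufficiently small dyadic $\rho$, the set $P_\rho:=\{z\in\sG_\rho\cap Q:\dist(z,\Sigma)\le\rho/100\}$ satisfies
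\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\#P_\rho\le\rho^{-2+2\theta}$;
\item $\ell_\rho(u,z)^2\le\rho^{-\theta}\sE(u,B(z,\rho))$ for all $z\in P_\rho$ and all $\Sigma$-admissible $u$ on $B(z,\rho)$.
\end{enumerate}
Then $\Sigma$ is removable and has Hausdorff dimension at most $2-2\theta$.
\end{lem}

\begin{proof}
The dimension bound follows from (a). By \ref{R1} and \ref{R2}, it suffices to take a continuous, compactly supported $u_0\in W^{1,2}(\bC\setminus\Sigma)$ and show that $u_0\in W^{1,2}_{\rm loc}(D)$ for each large half-disc $D\supset\Sigma\cap\bH$.

In each component of $D\setminus\Sigma$, replace $u_0$ by the harmonic function with the same boundary values, and call the result $u$. As $\Sigma\cup\partial D$ is connected, Beurling's estimate shows that $u$ is continuous. By the Dirichlet principle, it is $\Sigma$-admissible. The difference $d=u_0-u$ is continuous and vanishes on $\Sigma$. The functions $\operatorname{sgn}(d)(|d|-\varepsilon)_+$ vanish near $\Sigma$ and are bounded in $W^{1,2}(D)$, so $d\in W^{1,2}(D)$. It remains to treat $u$.

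Let $Q\subset D$ be a closed rectangle with sides parallel to the axes, let $\omega$ be the modulus of continuity of $u$ on $Q$, and let $[x,x']$ be a horizontal segment in the interior of $Q$. If $c$ lies strictly between $u(x)$ and $u(x')$, then $\{u=c\}\cap Q$ separates $x$ from $x'$ in $Q$. Since $Q$ is unicoherent, some component $C$ of this set does so too. Pick $\zeta\in C\cap[x,x']$. For small $\rho$, one of the following holds.
\begin{itemize}
\item $\zeta\notin\Sigma$. Then $c\in u([x,x']\setminus\Sigma)$.
\item $\diam C<\rho$. Then $B(\zeta,\rho)$ contains $x$ or $x'$, because its complement in $Q$ is connected.
\item $\zeta\in\Sigma$ and $\diam C\ge\rho$. Then $c$ is counted by $\ell_\rho(u,z)$ for some $z\in P_\rho$ with $|z-\zeta|\le\rho/100$.
\end{itemize}
Therefore,
\[
|u(x)-u(x')|\le\int_{[x,x']\setminus\Sigma}|\nabla u|+4\omega(\rho)+\sum_{z\in P_\rho:\ |\im z-\im x|\le\rho}\ell_\rho(u,z).
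\]
The balls $B(z,\rho)$ have bounded overlap. By (a), (b), and Cauchy--Schwarz, the integral of the last sum over $\im x$ is at most a constant times
\[
\rho\,\big(\rho^{-2+2\theta}\rho^{-\theta}\sE(u,D)\big)^{1/2}=\rho^{\theta/2}\sE(u,D)^{1/2}.
\]
This is summable over dyadic $\rho$, so the sum tends to zero on almost every horizontal line. On such a line, $|u(x)-u(x')|\le\int_{[x,x']\setminus\Sigma}|\nabla u|$ for all $x,x'$. The same holds for vertical lines. Thus $u$ is absolutely continuous on lines with square-integrable derivatives.
\end{proof}

\subsection{Loewner chains}\label{subsec:LC}

Let $W$ be c\`adl\`ag with $W(0)=0$. For $z\in\bH$ and $t$ less than the blow-up time $\tau(z)$, put
\[
Z_t=X_t+\ii Y_t:=g_t(z)-W(t),\qquad\Upsilon_t:=\frac{Y_t}{|g_t'(z)|},\qquad S_t:=\int_0^t\frac{\ud s}{|Z_s|^2}.
\]
We display the argument $z$ when needed. The Loewner equation gives
\begin{align}\label{eq:YU}
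Y_t=Y_0\,e^{-2S_t},\qquad\Upsilon_t=Y_0\exp\Big(-4\int_0^t(\sin\arg Z_s)^2\,\ud S_s\Big),
\end{align}
so both are continuous and decreasing. By the Koebe and Schwarz lemmas,
\begin{align}\label{eq:dist}
\tfrac12\Upsilon_t(z)\le\dist(z,\partial H_t)\le2\Upsilon_t(z).
\end{align}
It follows that
\begin{align}\label{eq:miss}
\Upsilon_s(z)\ge\rho\ \text{ for all }s\in[0,t]\cap[0,\tau(z))\quad\Longrightarrow\quad\Sigma_t\cap B(z,\rho/2)=\emptyset.
\end{align}
Indeed, the ball lies in $H_s$ before time $\tau(z)$. If $\tau(z)\le t$, then $\im g_s\to0$ on the whole ball as $s\uparrow\tau(z)$, by Harnack's inequality, so the ball misses $\overline{H_s}$ afterwards.

Let $\Sigma^\sigma$ be the range of the chain driven by $W(\sigma+\cdot)-W(\sigma)$. The composition rule for Loewner maps \cite[Lemma~2.4]{PS} gives
\begin{align}\label{eq:markov}
\Sigma_t\setminus\Sigma_\sigma=\Sigma_t\cap H_\sigma=f_\sigma\big(W(\sigma)+(\Sigma^\sigma_{t-\sigma}\cap\bH)\big),\qquad t\ge\sigma.
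\end{align}

We say that $z$ \emph{faces the tip} at time $t$ if $t<\tau(z)$ and $|X_t|\le Y_t$. The geodesic from the tip and its local scale are
\[
\Gamma_t(y):=f_t(W(t)+\ii y),\qquad r_t(y):=y\,|f_t'(W(t)+\ii y)|=\Upsilon_t(\Gamma_t(y)).
\]
By Koebe's theorems, the image under $f_t$ of $B(W(t)+\ii y,y/25)$ covers $B(\Gamma_t(y),r_t(y)/100)$, and
\begin{align}\label{eq:koebe}
|z-\Gamma_t(y)|<\frac{r_t(y)}{100}\quad\Longrightarrow\quad z\text{ faces the tip at time }t,\quad\frac y2\le Y_t(z)\le2y,\quad\Upsilon_t(z)\ge\frac{r_t(y)}2.
\end{align}
Using this to pass from the tip to a grid of points is a device of~\cite{MSY,Yuan}, adapted to c\`adl\`ag drivers in~\cite{PS}.

\section{Estimates for the forward flow with small jump variance}

Fix $\kappa_*\in(0,4]$. Let $\sW(\eta)$ be the class of drivers
\[
W(t)=\sqrt\kappa B(t)+\int_\bR v\,\widetilde N(t,\ud v),\qquad|\kappa-\kappa_*|\le\eta,\qquad\lambda:=\int_\bR v^2\,\nu(\ud v)\le\eta.
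\]
This class is invariant under Brownian scaling, although its members need not be. Implicit constants in $\lesssim$ depend only on $\kappa_*$. We work with the completed filtration $(\sF_t)$ of $W$. The main result of this section is Proposition~\ref{prop:revisit}.

\subsection{A supermartingale}

For $z=x+\ii y$, the generator of $Z$ is
\[
\sL G=\frac{2x\,\partial_xG-2y\,\partial_yG}{|z|^2}+\frac\kappa2\partial_x^2G+\int_\bR\big(G(z-v)-G(z)+v\,\partial_xG(z)\big)\nu(\ud v).
\]
Powers of $\sin\arg z$ are classical test functions for $\SLE$~\cite{RS}. We use
\[
F(z):=(y/|z|)^{3/4}.
\]
Jumps landing near the origin may make $\sL F$ large, so we first correct $F$ by a convolution.

\begin{lem}\label{lem:lyap}
There exist $\eta_0,\beta\in(0,1)$ such that for each $W\in\sW(\eta_0)$ there is a smooth function $G$ on $\bH$ with $F/2\le G\le2F$ and $\sL G\le-4\beta\,G/|z|^2$.
\end{lem}

\begin{proof}
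By Taylor's formula, the jump term in $\sL G$ equals $k*\partial_x^2G$, where the convolution is in $x$ and
\[
k(w):=\int_{vw>0}(|v|-|w|)_+\,\nu(\ud v),\qquad\int k=\frac\lambda2,\qquad k(w)\le\frac{\lambda}{|w|},\qquad|k'(w)|\le\frac{\lambda}{w^2}.
\]
For fixed $y$, put $\|G\|:=\sup_x\big(|G|+|z||\partial_xG|\big)/F$. We claim that
\begin{align}\label{eq:conv}
\|k*G\|\lesssim\lambda\|G\|.
\end{align}
Fix $z$ and split $k=k_1+k_2$ by a smooth cutoff at scale $|z|$, with $k_1$ supported in $|w|\le|z|/2$ and $k_2$ in $|w|\ge|z|/4$. On the support of $k_1$, the modulus $|z-w|$ is comparable to $|z|$, so the bound for this part follows from $\int k=\lambda/2$. For $k_2$, move the $x$-derivative onto the kernel. Then use $|k_2'(w)|\lesssim\lambda/w^2$, the bound $|G(z-w)|\le\|G\|\,y^{3/4}|x-w|^{-3/4}$, and
\[
\int_{|w|\ge|z|/4}|w|^{-j}|x-w|^{-3/4}\,\ud w\lesssim|z|^{1/4-j},\qquad j=1,2.
\]
This proves \eqref{eq:conv}.

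For small $\eta_0\le\min\{\kappa_*,1\}/2$, define
\[
G:=\sum_{n\ge0}(-2/\kappa)^n\,k^{*n}*F,\qquad\text{so that}\qquad\tfrac\kappa2G+k*G=\tfrac\kappa2F.
\]
This is the convolution of $F$ with a finite signed measure, so it is smooth, with bounded derivatives on each half-plane $y\ge y_0>0$. The second-order and jump terms of $\sL G$ add up to exactly $\frac\kappa2\partial_x^2F$. Since $\|F\|+\|y\partial_yF\|\lesssim1$, \eqref{eq:conv} gives $\|G-F\|+\|y\partial_y(G-F)\|\lesssim\lambda$. Differentiating $F$, we find
\[
\sL G=\frac38\,\frac{(\frac74\kappa-8)x^2-\kappa y^2}{|z|^4}\,F+O(\lambda)\,\frac F{|z|^2}.
\]
As $\kappa_*/2\le\kappa\le9/2$, the claim follows for small $\eta_0$.
\end{proof}

From now on, $W\in\sW(\eta_0)$.

\begin{lem}\label{lem:one}
For $z=x+\ii y\in\bH$, the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\PR[z\text{ faces the tip at a time when }Y_t\le\delta y]\lesssim\delta^\beta F(z)$ for $\delta>0$. In particular, $z$ ever faces the tip with probability $\lesssim F(z)$.
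\item $\PR[\inf_{t<\tau(z)}\Upsilon_t\le\delta y]\lesssim\delta^{\beta/2}F(z)$ for $\delta\le1/2$.
\item $\PR[z\text{ faces the tip at some time }t\ge T]\lesssim(y^2/T)^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M_t:=e^{2\beta S_t}G(Z_t)=(y/Y_t)^\beta G(Z_t)$. By It\^o's formula and Lemma~\ref{lem:lyap}, the process $M_t+2\beta\int_0^tM\,\ud S$ is a non-negative local supermartingale on $[0,\tau(z))$. The maximal inequality gives (a). Moreover,
\begin{align}\label{eq:occ}
\EX\int_0^{\tau(z)}e^{2\beta S_t}F(Z_t)\,\ud S_t\lesssim F(z).
\end{align}
Put $L_t:=\int_0^t(\sin\arg Z)^2\,\ud S\le S_t$. The integral in \eqref{eq:occ} is at least
\[
\int_0^{\tau(z)}e^{2\beta L}\,\ud L=\frac1{2\beta}\Big(\big(y/\inf\Upsilon\big)^{\beta/2}-1\Big),
\]
which gives (b). The same integral is also at least $y^{-2}\int_0^{\tau(z)}F(Z_t)^4\,\ud t$. So for some $t_0\le T$, we have $\EX[F(Z_{t_0})^4;\,t_0<\tau(z)]\lesssim y^2/T$. Applying (a) at time $t_0$ and Jensen's inequality gives (c).
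\end{proof}

\subsection{The trace and its stability}

\begin{lem}\label{lem:tip}
Fix $\alpha\in(0,\beta/6]$, $\delta\in(0,1)$, $x\in\bR$, and $R\ge1$. Outside an event of probability $\lesssim R^2\delta^{\beta/2}$, we have
\[
r_t(y)<y^\alpha\qquad\text{whenever }t\ge0,\ y\le\delta,\text{ and }\Gamma_t(y)\in B(x,R).
\]
\end{lem}

\begin{proof}
Suppose that this fails for some $y\in(2^{-j-1},2^{-j}]$, and put $\rho=2^{-(j+1)\alpha}$. By \eqref{eq:koebe}, some $z\in\sG_\rho\cap B(x,R+1)$ faces the tip with $Y_t\le2^{1-j}$ and $\im z\ge\Upsilon_t\ge\rho/2$. By Lemma~\ref{lem:one}(a), this has probability $\lesssim R^2\rho^{-2}(2^{-j}/\rho)^\beta\lesssim R^22^{-j\beta/2}$. Sum over $j$ with $2^{-j}<2\delta$.
\end{proof}

For $t\le T$ and $y\le1$, we have $|\Gamma_t(y)|\le\sup_{[0,T]}|W|+\sqrt{1+4T}$. So almost surely, $r_t(y)=O(y^\alpha)$ uniformly in $t\le T$. By \cite[Proposition~2.11]{PS}, such a bound implies that $\gamma(t):=\Gamma_t(0+)$ exists, is c\`adl\`ag, and generates the chain, and that each $\partial H_t$ is locally connected. In particular, each $f_t$ extends continuously to $\overline\bH$, and
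\begin{align}\label{eq:range}
\Sigma_t=\bR\cup\overline{\gamma[0,t]}.
\end{align}

\begin{lem}\label{lem:stable}
Let $W_n\in\sW(\eta_n)$ with $\eta_n\to0$, all built from the same Brownian motion $B$, and let $W=\sqrt{\kappa_*}B$. Along a subsequence, almost surely, $\gamma_n\to\gamma$ locally uniformly, and $f^n_t(W_n(t)+w)\to f_t(W(t)+w)$ locally uniformly in $(t,w)\in[0,\infty)\times\bH$.
\end{lem}

\begin{proof}
It suffices to prove convergence in probability. Doob's inequality gives $W_n\to W$ locally uniformly. The maps then converge by Gr\"onwall's inequality for the backward Loewner equation, along which imaginary parts increase. Lemma~\ref{lem:tip} gives $\sup_{t\le T}|\gamma_n(t)-\Gamma^n_t(\delta)|\le\delta^\alpha/\alpha$ with probability tending to one as $\delta\to0$, uniformly in $n$, and likewise for $\gamma$. Hence the traces converge.
\end{proof}

\subsection{Few balls are revisited}

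Fix $z_0$ with $\im z_0=1$, and write $\Lambda:=\log^2(1/\rho)$. Every visit of the trace, including one made by a jump, is detected by a nearby grid point.

\begin{lem}\label{lem:link}
Fix $\alpha\in(0,\beta/6]$. Let $\rho$ be small enough depending on $\alpha$, and put $\delta:=\rho^{1/\alpha}$. Outside an event of probability $\lesssim\delta^{\beta/2}$, whenever $\gamma(t)\in B(z_0,1/4)$, some $w\in\sG_\rho\cap B(z_0,1/2)$ faces the tip at time $t$ and satisfies
\[
|w-\gamma(t)|\le\Lambda\rho/4,\qquad\Upsilon_t(w)\ge\rho/2,\qquad Y_t(w)\ge\delta/2.
\]
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:tip} with $x=\re z_0$ and $R=2$. Let $y_*>0$ be the first $y$ such that $r_t(y)\ge\rho$ or $\Gamma_t(y)\notin B(z_0,1/3)$. As $\im\Gamma_t(y)\ge y$, we have $y_*\le2$. The length of $\Gamma_t(0,y_*]$ is
\[
\int_0^{y_*}r_t(y)\,\frac{\ud y}y\le\frac\rho\alpha+\rho\log\frac2\delta=o(\Lambda\rho).
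\]
So the geodesic has not left $B(z_0,1/3)$. Hence $r_t(y_*)=\rho$, which forces $y_*>\delta$. Now apply \eqref{eq:koebe}.
\end{proof}

Fixing a small $\rho$ and applying Lemma~\ref{lem:one}(c) to the finitely many points $w$, we obtain
\begin{align}\label{eq:transient}
\lim_{T\to\infty}\ \sup_{W\in\sW(\eta_0),\ \im z_0=1}\PR\big[\gamma[T,\infty)\cap B(z_0,1/4)\ne\emptyset\big]=0.
\end{align}

For $\im z>\rho$, define the stopping time
\[
\sigma_z:=\inf\{t<\tau(z):\Upsilon_t(z)\le\rho\}\in(0,\infty].
\]
Write $\sG:=\sG_\rho\cap B(z_0,1/5)$. We say that $z\in\sG$ is \emph{revisited after $\sigma$} if $\sigma_z\le\sigma<\infty$ and $\gamma[\sigma,\infty)$ meets $B(z,\rho/2)$.

\begin{prop}\label{prop:revisit}
Fix $n\ge1$. If $\rho$ is small enough, depending only on $n$ and $\kappa_*$, then for every stopping time $\sigma$,
\[
\PR\big[\text{more than }\rho^{-3/4}\text{ points of }\sG\text{ are revisited after }\sigma\big]\le\rho^n.
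\]
\end{prop}

\begin{proof}
Choose $\alpha\le\beta/6$ with $\beta/(2\alpha)>n$, put $\delta=\rho^{1/\alpha}$, and define
\[
\sS_t:=\big\{w\in\sG_\rho\cap B(z_0,1/2)\cap H_t:\ \rho/2\le\Upsilon_t(w)\le\Lambda\rho,\ \ Y_t(w)\ge\delta/2\big\}.
\]

{\bf Step 1.} We have the deterministic bound
\begin{align}\label{eq:sum}
\sum_{w\in\sS_t}F(Z_t(w))\lesssim\Lambda^3\rho^{-1/2}\qquad\text{for all }t.
\end{align}
Tile $\bH$ by the squares $Q_{j,k}=2^{-j}([k,k+1]\times[1,2])$, $j,k\in\bZ$. On $Q_{j,k}$, we have $F\lesssim(1+|k|)^{-3/4}$. Call a square occupied if it contains $Z_t(w)$ for some $w\in\sS_t$. By Koebe distortion, an occupied square has $\diam f_t(W(t)+Q_{j,k})\lesssim\Lambda\rho$, so it accounts for $\lesssim\Lambda^2$ points $w$. As $\delta/2\le Y_t(w)\le3/2$, only $\lesssim\Lambda$ rows $j$ are occupied. Each row has $\lesssim\rho^{-2}$ occupied squares, and the sum of $(1+|k|)^{-3/4}$ over them is $\lesssim\rho^{-1/2}$. This proves \eqref{eq:sum}.

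{\bf Step 2.} Let $T_w$ be the first time $t\ge\sigma$ at which $w$ faces the tip, provided that $w\in\sS_\sigma\cap\sS_t$. Otherwise, set $T_w=\infty$. If $T_w<\infty$, then $w\in\sS_s$ for all $s\in[\sigma,T_w]$, by \eqref{eq:YU}. The strong Markov property, Lemma~\ref{lem:one}(a), and \eqref{eq:sum} thus give, for every stopping time $\sigma'\ge\sigma$,
\[
\EX\big[\#\{w:\sigma'\le T_w<\infty\}\,\big|\,\sF_{\sigma'}\big]\le\mu:=C\Lambda^3\rho^{-1/2}.
\]
Let $N':=\#\{w:T_w<\infty\}$. As in Khas'minskii's lemma, conditioning successively at $T_{w_{m-1}},\dots,T_{w_1},\sigma$ gives
\[
\EX[(N')^m]\le m!\ \EX\,\#\{(w_1,\dots,w_m):T_{w_1}\le\dots\le T_{w_m}<\infty\}\le m!\,\mu^m.
\]

{\bf Step 3.} Assume the conclusion of Lemma~\ref{lem:link}. Suppose that $z$ is revisited at a time $t\ge\sigma$, and let $w$ be the point given by the lemma. Since $\sigma_z\le\sigma$, the point $z$ is within $2\rho$ of the complement of $H_\sigma$. By \eqref{eq:dist},
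\[
\Upsilon_\sigma(w)\le2(|w-z|+2\rho)\le\Lambda\rho.
\]
Hence $w\in\sS_\sigma\cap\sS_t$ and $T_w<\infty$. So the number of revisited points is $\lesssim\Lambda^2N'$. By Markov's inequality, the probability in question is at most
\[
C\delta^{\beta/2}+m!\,(C\Lambda^5\rho^{1/4})^m.
\]
Taking $m=4n+1$ finishes the proof.
\end{proof}

\section{Renormalization of the annulus resistance}

\subsection{Resistance}

For a closed set $\Sigma$ and $z=x+\ii y\in\bH$, let $\sR(\Sigma,z)\in[0,\infty]$ be the infimum of all finite $R$ such that
\[
\ell\big(u;z,\tfrac y{16},\tfrac y8\big)^2\le R\ \sE\big(u,B(z,\tfrac y4)\big)\qquad\text{for all $\Sigma$-admissible $u$ on }B(z,\tfrac y4).
\]
A bound on $\sR$ resembles the Loewner condition of Heinonen and Koskela~\cite{HK}, with energy counted only off $\Sigma$. The quantity $\sR$ is scale-invariant and increasing in $\Sigma$.\footnote{The set $\{\sR>h\}$ is a projection of a Borel set of triples $(\Sigma,z,u)$, so $\sR$ is universally measurable.} For $\eta\le\eta_0$, set
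\[
\pi_\eta(h):=\sup_{W\in\sW(\eta),\ z\in\bH}\PR\Big[\sup_{t\ge0}\sR(\Sigma_t,z)>h\Big].
\]
Fix a universal $h_0\ge1$ such that the squared oscillation of a harmonic function on $\overline{B(z,r/4)}$ is at most $h_0$ times its energy in $B(z,r)$. Then $\sR(\Sigma,z)\le h_0$ if $\Sigma$ misses $B(z,y/4)$.

For $\im z>\rho$, the \emph{resistance at scale $\rho$} is
\[
\sR^\rho_t(z):=\sR\big(\Sigma^{\sigma_z}_{t-\sigma_z},Z_{\sigma_z}(z)\big)\quad\text{if }t\ge\sigma_z,\qquad\sR_t^\rho(z):=h_0\quad\text{if }t<\sigma_z.
\]
By the strong Markov property,
\begin{align}\label{eq:cond}
\PR\Big[\sup_t\sR^\rho_t(z)>h\ \Big|\ \sF_{\sigma_z}\Big]\le\pi_\eta(h),\qquad h\ge h_0,\ W\in\sW(\eta).
\end{align}

\begin{lem}\label{lem:transport}
If $\sR^\rho_t(z)\le h$ and $u$ is $\Sigma_t$-admissible on $B(z,\rho)$, then $\ell_\rho(u,z)^2\le h\,\sE(u,B(z,\rho))$. Moreover, for $t\ge\sigma_z$, the value $\sR^\rho_t(z)$ depends on $t$ only through $\Sigma_t\cap B(z,\rho/2)$.
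\end{lem}

\begin{proof}
If $t<\sigma_z$, then $u$ is harmonic on $B(z,\rho/2)$ by \eqref{eq:miss}, and the choice of $h_0$ applies. Otherwise, write $Z=Z_{\sigma_z}(z)$, $Y=\im Z$, and $\varphi=f_{\sigma_z}(W(\sigma_z)+\cdot)$. Then $\varphi(Z)=z$ and $Y|\varphi'(Z)|=\rho$. By Koebe's theorems,
\[
\varphi(B(Z,Y/16))\supset B(z,\rho/64),\qquad\varphi(B(Z,Y/4))\subset B(z,4\rho/9).
\]
So $\ell_\rho(u,z)\le\ell(u\circ\varphi;Z,Y/16,Y/8)$. Both claims follow from \eqref{eq:markov} and the conformal invariance of harmonicity and energy.
\end{proof}

\subsection{The recursion}

\begin{prop}\label{prop:rec}
For each $n\ge1$ there is $\rho_n\in(0,1)$, depending only on $n$ and $\kappa_*$, such that for all $\rho\le\rho_n$, $h\ge h_0$, and $\eta\le\eta_0$,
\[
\pi_\eta(h)\le\rho^3\qquad\Longrightarrow\qquad\pi_\eta(\rho^{-3}h)\le\rho^n.
\]
\end{prop}

\begin{proof}
By scaling, it suffices to consider $z_0$ with $\im z_0=1$. Call $z\in\sG$ \emph{bad at time $t$} if $\sR_t^\rho(z)>h$. This implies $\sigma_z\le t$. Suppose that $\sR(\Sigma_t,z_0)>\rho^{-3}h$ for some $t$.

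{\bf Step 1: many points are bad.} There is a $\Sigma_t$-admissible $u$ on $B(z_0,1/4)$, of energy $E$, such that $\ell(u;z_0,\frac1{16},\frac18)>\rho^{-3/2}(hE)^{1/2}$. By Lemma~\ref{lem:transport}, Cauchy--Schwarz, and bounded overlap,
\[
\sum_{z\in\sG\text{ not bad at time }t}\ell_\rho(u,z)\lesssim\rho^{-1}(hE)^{1/2}.
\]
For small $\rho$, some level is therefore counted by $\ell(u;z_0,\frac1{16},\frac18)$ but by no term of this sum. The corresponding continuum meets every circle $\partial B(z_0,r)$ with $\frac1{16}\le r\le\frac18$, and all grid points within $\rho/100$ of it are bad. Each grid point is that close to the circles only for radii in an interval of length $\rho/50$. So at least $1/\rho$ points are bad at time $t$.

{\bf Step 2: some of them become bad one after another.} Put $m=n+1$. Assume that for each $z\in\sG$, at most $\rho^{-3/4}$ points are revisited after $\sigma_z$. By Proposition~\ref{prop:revisit}, this fails with probability at most $\#\sG\cdot\rho^{n+3}$.

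List the bad points in increasing order of $\sigma_z$, and let $z_m$ be the last one. Given $z_{i+1}$, one of the $\lfloor\rho^{-3/4}\rfloor+1$ points immediately preceding it is not revisited after $\sigma_{z_{i+1}}$. Call it $z_i$. For small $\rho$, the list is long enough to define $z_{m-1},\dots,z_1$. By \eqref{eq:range} and Lemma~\ref{lem:transport}, the point $z_i$ is already bad at time $\sigma_{z_{i+1}}$. Thus the event
\[
E(z_1,\dots,z_m):=\big\{\sigma_{z_1}\le\dots\le\sigma_{z_m}<\infty,\ z_i\text{ is bad at time }\sigma_{z_{i+1}}\text{ for }i<m,\ z_m\text{ is ever bad}\big\}
\]
occurs.

{\bf Step 3: conclusion.} Fix deterministic points $z_1,\dots,z_m$. Without its last requirement, $E(z_1,\dots,z_m)$ belongs to $\sF_{\sigma_{z_m}}$ and implies $E(z_1,\dots,z_{m-1})$. By \eqref{eq:cond} and induction, its probability is at most $\pi_\eta(h)^m$. Since $\#\sG\lesssim\rho^{-2}$, we obtain for small $\rho$
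\[
\pi_\eta(\rho^{-3}h)\le\#\sG\cdot\rho^{n+3}+(\#\sG\cdot\rho^3)^{n+1}\le\rho^n.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:finite}
There is $p_0=p_0(\kappa_*)>0$ with the following property. If $\eta\le\eta_0$ and $\pi_\eta(h_1)\le p_0$ for some $h_1$, then $\pi_\eta(h)=O(h^{-n})$ as $h\to\infty$, for every $n$.
\end{cor}

\begin{proof}
Take $p_0=\rho_6^3$, and assume $h_1\ge h_0$. Put $\varepsilon_1=\rho_6$, $\varepsilon_{k+1}=\varepsilon_k^2$, and $h_{k+1}=\varepsilon_k^{-3}h_k$. By induction, $\pi_\eta(h_k)\le\varepsilon_k^3$ and $h_k\le h_1\varepsilon_k^{-3}$. For $h\in[h_k,h_{k+1}]$, it follows that
\[
\pi_\eta(h)\le\varepsilon_{k+1}^{3/2}\le(h_1/h)^{1/2}.
\]
In particular, $\pi_\eta(\rho^{-7})\le\rho^3$ for all small $\rho$. One more application of Proposition~\ref{prop:rec} gives $\pi_\eta(\rho^{-10})\le\rho^n$ for each $n$ and all small $\rho$.
\end{proof}

\section{The initial estimate}

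In this section, we verify the hypothesis of Corollary~\ref{cor:finite} for small $\eta$. For $t\ge0$ and $y>0$, write
\[
W^{t,y}(s):=\frac{W(t+y^2s)-W(t)}y,\qquad\varphi_{t,y}(w):=f_t(W(t)+yw),
\]
and let $\Sigma^{t,y}$ be the range for $W^{t,y}$. Below, $V$ is an open disc with $\overline V\subset\bH$. By \eqref{eq:markov} and \eqref{eq:range}, we have the following for $T'\ge t+y^2T$.
\begin{enumerate}[label=(P)]
\item\label{P} If $\overline{\gamma[t+y^2T,T']}$ avoids $\varphi_{t,y}(V)$ and $u$ is $\Sigma_{T'}$-admissible on $\varphi_{t,y}(V)$, then $u\circ\varphi_{t,y}$ is $\Sigma^{t,y}_T$-admissible on $V$, with the same energy.
\end{enumerate}

\subsection{The limiting curve}

Let $W=\sqrt{\kappa_*}B$. By~\cite{RS}, the trace $\gamma$ is a simple curve from $0$ to $\infty$ in $\bH\cup\{0\}$. By the Schoenflies theorem, a homeomorphism of $\bH$ carries it onto the imaginary axis. So each $\gamma(t)$, $t>0$, has arbitrarily small \emph{standard neighborhoods}: Jordan domains $U$ such that $U\setminus\gamma$ has two components, one in each component of $\bH\setminus\gamma$.

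Given $w^-,w^+\in V$ and $T>0$, let
\[
A:=\big\{w^-,w^+\text{ lie in different components of }\bH\setminus\gamma,\text{ and }\gamma[T,\infty)\cap\overline V=\emptyset\big\}.
\]
Let $A_{t,y}$ be the same event for $W^{t,y}$. It has the same probability. The map $\varphi_{t,y}$ is a homeomorphism from the complement of the trace of $W^{t,y}$ onto $\bH\setminus\gamma$, and $\varphi_{t,y}(\overline V)$ shrinks to $\gamma(t)$ as $y\to0$. This gives the following.
\begin{enumerate}[label=(S)]
\item\label{S} If $U$ is a standard neighborhood of $\gamma(t)$, then $\varphi_{t,y}(\overline V)\subset U$ for all small $y$. If, for such a $y$, the event $A_{t,y}$ holds, then $\varphi_{t,y}(w^\pm)$ lie in different components of $U\setminus\gamma$, and $\gamma[t+y^2T,\infty)$ avoids $\varphi_{t,y}(\overline V)$.
\end{enumerate}

\subsection{Crossing a strand}

Given $w^\pm,V,T$, and $M<\infty$, call a driver \emph{crossable} if every $\Sigma_T$-admissible function $u$ on $V$ satisfies
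\[
\inf_\psi\ \operatorname{osc}_\psi u\le M\,\sE(u,V)^{1/2},
\]
where $\psi$ ranges over all paths from $w^-$ to $w^+$ in $V$. These paths are allowed to meet $\Sigma_T$.

\begin{lem}\label{lem:cross}
For each $p\in(0,1/12)$, there exist $w^\pm,V,T,M$, and $\eta>0$ such that $\PR[A]\ge1-p$ for $\SLE_{\kappa_*}$, and each $W\in\sW(\eta)$ is crossable with probability at least $1-2p$.
\end{lem}

\begin{proof}
Given $T\ge4$, $y<T^{-1/2}$, and $N$, write $\varphi_i=\varphi_{i,y}$ for $i=1,2,3$. Call $W$ \emph{good} if:
\begin{enumerate}[label=(\roman*)]
\item the sets $\varphi_i(\overline V)$ are disjoint and lie in $V$, at distance more than $1/N$ from $\partial V$;
\item $\overline{\gamma[i+y^2T,T]}$ avoids $\varphi_i(\overline V)$ for each $i$;
\item for each $i$, the points $w^-,w^+$ are joined to $\varphi_i(w^-),\varphi_i(w^+)$, in some order, by two paths in $V$ of length less than $N$ and at distance more than $1/N$ from $\Sigma_T\cup\partial V$.
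\end{enumerate}

{\bf Step 1: choice of parameters.} Consider $\SLE_{\kappa_*}$. By scaling, we can choose $L$ so that $\gamma$ separates the points $w^\pm=\pm L+\ii$ with probability at least $1-p/40$. Next choose $V$ so large that, with probability at least $1-p/10$, it contains the closures of disjoint standard neighborhoods $U_i$ of $\gamma(i)$, together with paths in $\bH\setminus\gamma$ from both $w^\pm$ to each $U_i$. Then choose $T\ge4$ with $\PR[A]\ge1-p/20$. Finally, choose $y$ so small that, with probability at least $1-p/5$, such $U_i$ exist and contain $\varphi_i(\overline V)$.

On this last event intersected with $A\cap A_{1,y}\cap A_{2,y}\cap A_{3,y}$, property \ref{S} shows that the driver is good for some $N$. We can therefore fix $N$ such that $\sqrt{\kappa_*}B$ is good with probability at least $1-p/2$. Conditions (i)--(iii) are open under uniform convergence of $\gamma|_{[0,T]}$ and of $\varphi_i|_{\overline V}$. By Lemma~\ref{lem:stable}, there is $\eta>0$ such that every $W\in\sW(\eta)$ is good with probability at least $1-p$.

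{\bf Step 2: a tree of good intervals.} Declare all drivers $0$-good. Call $W$ \emph{$(k+1)$-good} if it is good and at least two of the three drivers $W^{i,y}$ are $k$-good. These events decrease in $k$ and depend only on $W|_{[0,T]}$. The three processes $W^{i,y}$ belong to $\sW(\eta)$, and their restrictions to $[0,T]$ are independent. Hence
\[
q_k:=\sup_{W\in\sW(\eta)}\PR[W\text{ is not $k$-good}]\qquad\text{satisfies}\qquad q_0=0,\quad q_{k+1}\le p+3q_k^2.
\]
This is a union bound, so no independence between $W$ and the $W^{i,y}$ is required. By induction, $q_k\le2p$. So with probability at least $1-2p$, the driver is $k$-good for all $k$.

{\bf Step 3: the path.} Assume that $W$ is $k$-good for all $k$, and let $u$ have energy $E$. By the gradient estimate for harmonic functions, $u$ varies by $\lesssim N^2E^{1/2}$ along the paths in (iii). Fix $k\ge1$. By (i), there is $i$ such that $W^{i,y}$ is $(k-1)$-good and $\sE(u,\varphi_i(V))\le E/2$. By (ii) and \ref{P}, we may repeat the argument with $W^{i,y}$ and $u\circ\varphi_i$.

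After $k$ steps, the points $w^\pm$ are joined to $\Phi(w^\pm)$, in some order, by paths along which $u$ has total variation
\[
\lesssim N^2\sum_{j\ge0}(2^{-j}E)^{1/2}\lesssim N^2E^{1/2}.
\]
Here $\Phi$ is a composition of $k$ holomorphic maps from $V$ into the compact set $V_N:=\{w\in V:\dist(w,\partial V)\ge1/N\}$. By the Schwarz--Pick lemma, such maps contract the hyperbolic metric of $V$ by a fixed factor. So the arc $\Phi([w^-,w^+])\subset V_N$, which completes the path, has diameter tending to zero as $k\to\infty$. Since $u$ is uniformly continuous on $V_N$, the driver is crossable with $M=CN^2$.
\end{proof}

\subsection{Circuits in an annulus}

\begin{prop}\label{prop:seed}
For each $p\in(0,1)$, there exist $\eta\in(0,\eta_0]$ and $h<\infty$ such that $\pi_\eta(h)\le p$.
\end{prop}

\begin{proof}
Otherwise, by scaling, there are $W_n\in\sW(1/n)$ and $z_n$ with $\im z_n=1$ such that
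\begin{align}\label{eq:contra}
\PR\big[\sup_t\sR(\Sigma_t^n,z_n)>n\big]>p\qquad\text{for all large }n.
\end{align}
For $n\ge h_0$, this event requires the range to meet $B(z_n,1/4)$. By \eqref{eq:miss} and Lemma~\ref{lem:one}(b), that has probability $\lesssim F(z_n)$, so $(z_n)$ is bounded. Pass to a subsequence along which $z_n\to z$ and the convergence in Lemma~\ref{lem:stable} holds, with limit $\gamma$. By \eqref{eq:transient}, choose $T_0$ so that each $\gamma_n[T_0,\infty)$ meets $B(z_n,1/4)$ with probability at most $p/10$.

Let $\mathbb A=\{w:\frac1{16}<|w-z|<\frac18\}$. Almost surely, $\mathbb A$ contains a loop of winding number one around $z$ that meets $\gamma$ only at finitely many points $\gamma(t)$ with $t$ rational, passing once through each from one side of $\gamma$ to the other. To see this, straighten $\gamma$ by the Schoenflies homeomorphism and approximate the image of a circle by a polygon. So there is a deterministic, finite, non-empty set $\sT$ of times such that, with probability at least $1-p/10$, such a loop exists with all crossing times in $\sT$.

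Apply Lemma~\ref{lem:cross} with $p/(20\,\#\sT)$ in place of $p$, to get $w^\pm,V,T,M$. Choose $y$ so small that, with probability at least $1-p/5$, the loop exists and each of its crossing points $\gamma(t)$ has a standard neighborhood $U_t$ with $\varphi_{t,y}(\overline V)\subset U_t$ and $\overline{U_t}\subset\mathbb A$. Let $\mathcal O$ be the intersection of this event with all $A_{t,y}$, $t\in\sT$. Then $\PR[\mathcal O]\ge1-p/4$. Put $T_1=T_0+\max\sT+y^2T$.

On $\mathcal O$, property \ref{S} lets us reroute each passage of the loop, inside $U_t$, through the two points $\varphi_{t,y}(w^\pm)$. We obtain finitely many polygonal paths in $\mathbb A\setminus\gamma$ with the following property: however the pairs $\varphi_{t,y}(w^\pm)$ are joined inside $U_t$, the result is a loop of winding number one. By Lemma~\ref{lem:stable}, for all large $n$ and after slightly moving the endpoints of these paths:
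\begin{itemize}
\item the paths and the sets $U_t$ lie in the annulus $\mathbb A+z_n-z$;
\item the paths end at the points $\varphi^n_{t,y}(w^\pm)$, have bounded length, and stay at a distance bounded below from $\Sigma^n_{T_1}$;
\item $\varphi^n_{t,y}(\overline V)$ lies in $U_t$ and avoids $\overline{\gamma_n[t+y^2T,T_1]}$.
\end{itemize}

Suppose also that all $W_n^{t,y}$, $t\in\sT$, are crossable. For large $n$, this fails with probability at most $p/10$. Let $u$ be $\Sigma^n_{T_1}$-admissible on $B(z_n,1/4)$, with energy $E$. Use the gradient estimate on the polygonal paths, and use \ref{P} and crossability in the gaps. For each $\varepsilon>0$, we get a loop around the annulus on which $u$ oscillates by at most $CE^{1/2}+\varepsilon$. Here $C<\infty$ is random, but independent of $n$ and $u$. Every continuum crossing the annulus meets this loop. Hence $\sR(\Sigma^n_{T_1},z_n)\le C^2$.

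The upper limit of the probabilities in \eqref{eq:contra} is thus at most $p/10+p/4+p/10<p$, a contradiction.
\end{proof}

\section{Removability for L\'evy drivers}

We now prove the results stated in the introduction, first for martingale drivers and then in general.

\subsection{Martingale drivers with small jump variance}

\begin{thm}\label{thm:small}
For each $\kappa_*\in(0,4]$, there exists $\eta=\eta(\kappa_*)>0$ such that the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\pi_\eta(h)=O(h^{-n})$ for every $n$.
\item For each $W\in\sW(\eta)$, almost surely, all $\Sigma_t$ are removable and have Hausdorff dimension at most $2-\beta/4$.
\end{enumerate}
\end{thm}

\begin{proof}
Item (a) follows from Corollary~\ref{cor:finite} and Proposition~\ref{prop:seed} with $p=p_0$.

For (b), put $\theta=\beta/8$ and fix a closed rectangle $Q\subset\bH$. By Lemma~\ref{lem:one}(b), the expected number of $z\in\sG_\rho\cap Q$ with $\sigma_z<\infty$ is $O(\rho^{-2+4\theta})$. By \eqref{eq:cond} and (a), the probability that $\sup_t\sR^\rho_t(z)>\rho^{-\theta}$ for some $z\in\sG_\rho\cap Q$ is $O(\rho)$. By Borel--Cantelli, almost surely for all small dyadic $\rho$,
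\[
\#\{z\in\sG_\rho\cap Q:\sigma_z<\infty\}\le\rho^{-2+2\theta},\qquad\max_{z\in\sG_\rho\cap Q}\ \sup_t\sR^\rho_t(z)\le\rho^{-\theta}.
\]
Let $Q$ run through a sequence exhausting $\bH$. By \eqref{eq:miss} and Lemma~\ref{lem:transport}, the hypotheses of Lemma~\ref{lem:criterion} then hold for all $\Sigma_t$ simultaneously.
\end{proof}

\subsection{Adding drift and macroscopic jumps}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Set $\kappa_0:=4+\eta(4)$. Given $\kappa\in(0,\kappa_0)$, put $\kappa_*=\min\{\kappa,4\}$ and choose $\varepsilon\in(0,1)$ with $\int_{|v|\le\varepsilon}v^2\,\nu(\ud v)\le\eta(\kappa_*)$. The driver \eqref{eq:driver} is the sum of
\[
W^0(t)=a't+\sqrt\kappa B(t)+\int_{|v|\le\varepsilon}v\,\widetilde N(t,\ud v)
\]
for some $a'\in\bR$, and an independent compound Poisson process. Since $\kappa>0$, Girsanov's theorem shows that on bounded time intervals, the law of $W^0$ is equivalent to that of a member of $\sW(\eta(\kappa_*))$. So Theorem~\ref{thm:small}(b) holds for $W^0$.

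Let $J_0=0$, and let $J_1<J_2<\cdots$ be the jump times of the compound Poisson process. There are finitely many in each bounded interval. Each process $W^0(J_i+\cdot)-W^0(J_i)$ has the law of $W^0$ and agrees with $W(J_i+\cdot)-W(J_i)$ on $[0,J_{i+1}-J_i)$. Let $t\in[J_i,J_{i+1}]$. By \eqref{eq:markov} and \ref{R1}, the set $\Sigma_t\setminus\Sigma_{J_i}$ has dimension at most $2-\beta/4$ and is removable in $H_{J_i}$. The latter is a component of $\bC\setminus\Sigma_{J_i}$. The theorem follows from \ref{R2} by induction on $i$, starting from $\Sigma_0=\bR$.
\end{proof}

\subsection{Arbitrary diffusivity}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
If $\kappa=4$, then $\partial K_t$ is a closed subset of $\Sigma_t$, and Theorem~\ref{thm:range} applies. If $\kappa\ne4$, then $H_t$ is almost surely a H\"older domain by \cite[Theorem~1.5]{PS}. Boundaries of simply connected planar H\"older domains are removable for continuous $W^{1,2}$ functions \cite[Theorem~2 and Corollary~2]{JS}. We apply this after a M\"obius map that makes $H_t$ bounded, and add $\bR$ using \ref{R1} and \ref{R2}.
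\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weld}]
For $\kappa\ne4$, the continuous extension follows from the H\"older property. For $\kappa=4$, the decomposition in the proof of Theorem~\ref{thm:range} expresses $f_t$ as a finite composition of translations and of maps that extend continuously by the discussion preceding \eqref{eq:range}.

If both hulls have empty interior, then $f_t$ and $f$ are proper continuous surjections $\overline\bH\to\overline\bH$ with the same fibers. Hence $f=\Phi\circ f_t$ for a homeomorphism $\Phi$ of $\overline\bH$. This homeomorphism preserves $\bH$ and is conformal on $\bH\setminus\partial K_t$. By Theorem~\ref{thm:boundary} and \ref{R3}, it is a conformal automorphism of $\bH$. Since $\Phi(z)-z\to0$ at infinity, it is the identity.
\end{proof}

\end{document}
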